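\documentclass{amsart}

\usepackage{amsmath, amssymb}
\usepackage{mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarkthm}{Remark}[theorem]
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\opn}{\operatorname}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\wt}{\widetilde}
\newcommand{\scK}{\mathscr{K}}
\newcommand{\scP}{\mathscr{P}}

\begin{document}

\title[Stable cohomology of connected groups]{The Stable Cohomology of Connected Algebraic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a connected complex linear algebraic group $G$ and arbitrary coefficients, we compute the values of the characteristic classes of $G$-torsors at the generic point. The classes of odd degree vanish, and those of even degree are universal polynomials in an integral lift of the Tits class.

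If $\pi_1(G)$ is torsion-free, then all reduced characteristic classes vanish generically, in every cohomology theory that is a module over complex cobordism.

We apply these results to the quotient varieties $V/G$ of simply connected groups, including $E_8$, and of half-spin groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{Introduction}
Let $G$ be a linear algebraic group over $\C$ and $A$ an abelian group. A class $c\in H^i(\B G;A)$ assigns a class $c(P)\in H^i(X;A)$ to each algebraic $G$-torsor $P$ over a smooth connected variety $X$. We write $c(P)_\eta$ for its image in
\[H^i(\eta;A):=\varinjlim_{U} H^i(U(\C);A),\]
where $U$ runs over the dense Zariski open subsets of $X$. For finite $A$ this group is the Galois cohomology of $\C(X)$. The class $c$ is \emph{negligible} if $c(P)_\eta=0$ for all $X$ and $P$. The quotient of $H^i(\B G;A)$ by the negligible classes is the \emph{stable cohomology} $H^i_s(G;A)$.

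Stable cohomology was introduced by Bogomolov \cite{Bo92}. Its unramified classes obstruct the stable rationality of $V/G$, where $V$ is a generically free representation. For connected groups, Bogomolov \cite{Bo87} showed that there is no unramified cohomology in degree $2$, and in \cite{Bo86} he took up the stable rationality of $V/G$ for simply connected $G$. Unramified cohomology in degree $3$ was treated by Merkurjev \cite{Me}, Garibaldi \cite{Ga} and Baek \cite{Ba}.

The problem of computing the stable cohomology of connected groups was studied by Bogomolov, Petrov and Tschinkel \cite{BPT} and by Tezuka and Yagita \cite{TY}. These works use coefficients of prime order and proceed group by group. A general answer cannot be reached by listing classes, since $H^*(\B G;\Z)$ is unknown even for $G=E_8$. Nor do prime coefficients suffice: the Pontryagin square of a class in $H^2(\eta;\Z/2)$ may be nonzero although its reduction modulo $2$ always vanishes.

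We give one formula for $c(P)_\eta$ that covers all groups, degrees and coefficients. The essential case is that of a semisimple group $G$ (see Lemma \ref{lem:reduction}). Let $T$ be a maximal torus and $\pi=\pi_1(G)$. The \emph{Tits class} $t(P)\in H^2(\eta;\pi)$ is the obstruction to lifting $P$ to the simply connected cover. Fix a surjection $\Gamma\to\pi$ from a lattice $\Gamma$, and let
\[\scP=\opn{Sym}(\Gamma^\vee)\otimes\Q,\]
with $\Gamma^\vee$ in degree $2$. The ring $H^*(\eta;\Z)$ is torsion-free (Proposition \ref{pro:torsionfree}), so $t(P)$ lifts to a class $b\in H^2(\eta;\Gamma)$. Every $f\in\scP$ then has a value $f(b)\in H^*(\eta;\Q)$.

\begin{theorem}\label{thmFormula}
Let $G$ be semisimple. There is a homomorphism of graded abelian groups $\Phi:H^*(\B T;\Z)\to\scP$ with the following properties, for every torsor $P$ and every lift $b$ of $t(P)$.
\begin{enumerate}
\item For all $g\in H^*(\B T;\Z)$, the class $\Phi(g)(b)$ lies in $H^*(\eta;\Z)$.
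\item If $c\in H^i(\B G;A)$ restricts to $\sum_j g_j\otimes a_j\in H^i(\B T;\Z)\otimes A$, then
\[c(P)_\eta=\sum_j\Phi(g_j)(b)\otimes a_j.\]
\end{enumerate}
In particular, two torsors over $X$ with the same Tits class have the same characteristic classes at the generic point.
\end{theorem}

\begin{remarkthm}
The map $\Phi$ is obtained from the root datum by linear algebra; see \eqref{eq:Phi}. By Lemma \ref{lem:reduction}, it follows that for every connected group a class vanishing on a maximal torus is negligible. Hence $H^i_s(G;A)=0$ for all odd $i$.
\end{remarkthm}

When there is no Tits class, we obtain a statement about generalized cohomology.

\begin{theorem}\label{thmMU}
Let $G$ be connected with $\pi_1(G)$ torsion-free, and let $E$ be a module spectrum over $MU$. For every reduced class $c\in\wt{E}^*(\B G)$ and every $G$-torsor $P$ over $X$, the class $c(P)$ vanishes on a dense Zariski open subset of $X$. In particular, $H^i_s(G;A)=0$ for all $i>0$ and all $A$.
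\end{theorem}

\begin{remarkthm}
For simply connected simple groups and $A=\Z/p$, vanishing results of this kind are due to \cite{BPT} and \cite{TY}. In that case we claim only the uniform proof.
\end{remarkthm}

Suppose next that $G$ is semisimple and $\pi$ is cyclic. Fix a faithful character of $\pi$. Let $d(G)$ be the greatest common divisor of the dimensions of those representations of the simply connected cover on which $\pi$ acts by this character.

\begin{theorem}\label{thmCyclic}
If $\pi$ is cyclic, then $H^i_s(G;\Q/\Z)$ is cyclic for each $i>0$, and the order of $\bigoplus_{i>0}H^i_s(G;\Q/\Z)$ divides $d(G)$.
\end{theorem}

For instance, this order divides $27$ for the adjoint group of type $E_6$, and divides $8$ for that of type $E_7$.

Our application concerns quotient varieties. A cohomology class has \emph{coniveau at least one} if it vanishes on a dense Zariski open subset.

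\begin{theorem}\label{thmQuotient}
Let $V$ be a generically free representation of a connected group $G$, and $X$ a smooth projective variety stably birational to $V/G$.
\begin{enumerate}
\item Every class of odd degree in $H^*(X;A)$ has coniveau at least one.
\item Suppose that $\pi_1(G)$ is torsion-free, or that $G$ is a half-spin group. Then every class of positive degree in $H^*(X;A)$ has coniveau at least one. Moreover, for $x_0\in X(\C)$, the integral cohomology class $[\Delta_X]-[X\times x_0]$ vanishes on $U\times X$ for some dense open $U\subset X$.
\end{enumerate}
\end{theorem}

\begin{remarkthm}
We do not prove that these varieties are stably rational, and Theorem \ref{thmQuotient} says nothing about unramified classes that fail to lift to $H^*(X;A)$. Invariants that do not come from $H^*(\B G;A)$ in their own degree, such as the Rost invariant, are likewise outside the scope of Theorem \ref{thmFormula}. Theorem \ref{thmCyclic} is a bound, and we do not determine the exact orders in general.
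\end{remarkthm}

The proofs rest on a comparison between cohomology and $K$-theory. The integral cohomology of $G/T$ need not be generated by first Chern classes, but its $K$-theory is generated by line bundles. This is the fact behind Panin's computation \cite{Pa} of the algebraic $K$-theory of twisted flag varieties in terms of Tits algebras. At the generic point the topological Chern character has no denominators, and this allows us to carry the information back to integral cohomology.

In Section \ref{SecGeneric} we recall the cohomology of the generic point and prove the integrality of the Chern character. Section \ref{SecFlag} describes the rational cohomology and the $K$-theory of the flag bundle of a torsor. In Section \ref{SecBasis} we construct a universal basis for its integral cohomology and prove Theorem \ref{thmFormula}. Theorem \ref{thmMU} is proved in Section \ref{SecMU}. Section \ref{SecCyclic} contains the proof of Theorem \ref{thmCyclic} and a closer study of half-spin groups. The proof of Theorem \ref{thmQuotient} occupies Section \ref{SecQuotient}.

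\section{The cohomology and $K$-theory of the generic point}\label{SecGeneric}
Fix a smooth connected complex variety $X$. For a morphism of smooth varieties $W\to X$ and a cohomology theory $E$, put
\[E^*(W_\eta)=\varinjlim_U E^*(W_U(\C)).\]
The spaces $W_U(\C)$ have the homotopy types of finite complexes of bounded dimension. Filtered colimits are exact, so the coefficient sequences and the Atiyah--Hirzebruch spectral sequence pass to the limit. We write
\[\Lambda=H^*(\eta;\Z),\qquad \Lambda_\Q=\Lambda\otimes\Q=H^*(\eta;\Q).\]
A function $u\in\C(X)^\times$ gives a class $[u]\in\Lambda^1$, pulled back from the generator of $H^1(\C^\times;\Z)$. Let $\Lambda'\subset\Lambda$ be the subring generated by these classes.

\begin{proposition}[cf. Colliot-Th\'el\`ene and Voisin, Theorem 3.1, \cite{CTV}, 2012]\label{pro:torsionfree}
The ring $\Lambda$ is torsion-free, and $\Lambda=\Lambda'+N\Lambda$ for every integer $N>0$.
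\end{proposition}
\begin{proof}
By the norm residue theorem of Rost and Voevodsky \cite{Vo}, the ring $H^*(\eta;\Z/N)$ is generated by Kummer classes. Hence $\Lambda'\to H^*(\eta;\Z/N)$ is surjective. Both assertions follow from the Bockstein sequence.
\end{proof}

Let $K^*$ denote $\Z/2$-graded complex topological $K$-theory. For an element of a graded ring, we say that it \emph{has filtration $\geq j$} if its components of degree less than $j$ vanish.

\begin{lemma}\label{lem:leading}
Suppose that $H^*(W_\eta;\Z)$ is torsion-free. Then:
\begin{enumerate}
\item $H^*(W_\eta;A)=H^*(W_\eta;\Z)\otimes A$ for every abelian group $A$;
\item the Chern character $\ch:K^*(W_\eta)\to H^*(W_\eta;\Q)$ is injective;
\item $H^j(W_\eta;\Z)$ is the set of degree $j$ components of the elements of $\ch K^*(W_\eta)$ of filtration $\geq j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is the universal coefficient theorem. The differentials of the Atiyah--Hirzebruch spectral sequence vanish rationally, and therefore vanish. So the graded group of $K^*(W_\eta)$ for the skeletal filtration is $H^*(W_\eta;\Z)$. The Chern character preserves filtrations and induces the inclusion $H^*(W_\eta;\Z)\subset H^*(W_\eta;\Q)$ on graded groups \cite{AH}. This gives (2) and (3).
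\end{proof}

Symbols lift to any cohomology theory, an observation used by Ershov (Lemma 2.1, \cite{Er}) to show that generic Atiyah--Hirzebruch spectral sequences collapse. It also controls the denominators of the Chern character.

\begin{proposition}\label{pro:integral}
We have $\ch K^*(\eta)=\Lambda$ inside $\Lambda_\Q$.
\end{proposition}
\begin{proof}
A function $u$ also gives a class in $K^1(\eta)$, pulled back from $\C^\times$, whose Chern character is $[u]$. These classes generate a subring $K'\subset K^*(\eta)$ with $\ch K'=\Lambda'$.

We claim that $K^*(\eta)=K'+NK^*(\eta)$ for all $N>0$. Suppose that $\ch\xi$ has filtration $\geq j$. By Lemma \ref{lem:leading} and Proposition \ref{pro:torsionfree}, its component of degree $j$ is $\lambda'+N\lambda$, with $\lambda'\in\Lambda'$ and $\lambda\in\Lambda$ of degree $j$. Subtract from $\xi$ the element of $K'$ with Chern character $\lambda'$, and $N$ times an element with leading term $\lambda$. The remainder has filtration $\geq j+1$. The claim follows by descending induction on $j$.

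The components of the Chern character are rational polynomials in Chern classes, taken on the suspension in the case of $K^1$. Since dimensions are bounded, there is an $N$ with $N\ch K^*(\eta)\subset\Lambda$. For this $N$,
\[\ch K^*(\eta)=\Lambda'+N\ch K^*(\eta)\subset\Lambda.\]
The reverse inclusion now follows from Lemma \ref{lem:leading} (3), by descending induction on the degree.
\end{proof}

Applying this to topological line bundles, we obtain
\begin{equation}\label{eq:divided}
x^k/k!\in\Lambda\quad\textrm{for all }x\in\Lambda^2\textrm{ and }k\geq0.
\end{equation}
On sums of symbols these are the divided powers considered by Kahn \cite{Ka}.

\section{The flag bundle of a torsor}\label{SecFlag}
We first dispose of the groups that are not semisimple.

\begin{lemma}\label{lem:reduction}
Let $G$ be connected and $G'$ the derived group of a Levi subgroup. Every $G$-torsor over $X$ reduces to $G'$ on a dense open subset. The group $\pi_1(G')$ is the torsion subgroup of $\pi_1(G)$.
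\end{lemma}
\begin{proof}
Let $L$ be the Levi subgroup. Over the field $\C(X)$ every $G$-torsor reduces to $L$, since torsors under unipotent groups are trivial. It then reduces to $G'$ by Hilbert's Theorem 90, since $L/G'$ is a split torus. The last assertion follows from $\pi_1(G)=\pi_1(L)$ and the homotopy sequence of $G'\to L\to L/G'$.
\end{proof}

In the rest of this section and in the next, $G$ is semisimple and $P$ is a $G$-torsor over $X$. Let
\[F=G/T,\qquad Y=P/T,\qquad S=H^*(\B T;\Z).\]
We identify the degree $2$ part of $S$ with the character group of $T$. The variety $F$ is homotopy equivalent to the flag manifold, so $H^*(F;\Z)$ is free and concentrated in even degrees. By Borel \cite{Bor}, the restriction
\[S\otimes\Q\to H^*(F;\Q),\qquad g\mapsto\bar g,\]
is surjective, and its kernel is generated by the Weyl group invariants of positive degree. The $T$-torsor $P\to Y$ gives a ring homomorphism $S\to H^*(Y;\Z)$, which we write as $g\mapsto g_Y$.

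\begin{proposition}\label{pro:flagH}
\begin{enumerate}
\item The restriction $H^*(Y_\eta;\Z)\to H^*(F;\Z)$ is surjective. Any homogeneous lifts of a homogeneous basis of $H^*(F;\Z)$ form a $\Lambda$-basis of $H^*(Y_\eta;\Z)$. In particular, $H^*(Y_\eta;\Z)$ is torsion-free.
\item There is an isomorphism of graded $\Lambda_\Q$-algebras
\begin{equation}\label{eq:rational}
H^*(Y_\eta;\Q)\cong\Lambda_\Q\otimes H^*(F;\Q)
\end{equation}
taking $g_Y$ to $1\otimes\bar g$ for all $g\in S$.
\end{enumerate}
\end{proposition}
\begin{proof}
As $G$ is connected, the Serre spectral sequence has $E_2=\Lambda\otimes H^*(F;\Z)$. It collapses rationally, because the classes $\bar g$ span $H^*(F;\Q)$. Its $E_2$ page is torsion-free, so it collapses integrally. This proves (1).

The rational Weyl group invariants are spanned by orbit sums of powers of characters, hence by the components of the Chern characters of representations of $G$. The vector bundles associated with $P$ are algebraic, so they are generically trivial. Therefore $g_Y=0$ in $H^*(Y_\eta;\Q)$ for every invariant $g$ of positive degree. Thus $1\otimes\bar g\mapsto g_Y$ defines a homomorphism of $\Lambda_\Q$-algebras. It is bijective by the Leray--Hirsch theorem.
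\end{proof}

From now on we use \eqref{eq:rational} as an identification. To describe $K^*(Y_\eta)$ we need line bundles for all weights of the simply connected cover $G^{sc}$. Let $T^{sc}\subset G^{sc}$ be the preimage of $T$.

\begin{theorem}[Hodgkin, \cite{Ho}, 1975; see also \cite{Pi}, \cite{St}]\label{thm:Hodgkin}
The homomorphism from the representation ring $R(T^{sc})$ to $K^0(F)=K^*(F)$ is surjective.
\end{theorem}

Let $\Gamma_0$ be the kernel of $\Gamma\to\pi$, and put $Z=\Gamma_0\otimes\C^\times$. The isogeny $Z\to\Gamma\otimes\C^\times$ has kernel $\pi$. Embedding $\pi$ diagonally, define
\[\wt G=(G^{sc}\times Z)/\pi,\qquad \wt T=(T^{sc}\times Z)/\pi.\]
Then $\wt G\to G\times(\Gamma\otimes\C^\times)$ is a covering with kernel $\pi$.

Let $b\in H^2(\eta;\Gamma)$ lift $t(P)$. After shrinking $X$, it is the Chern class of a topological $\Gamma\otimes\C^\times$-bundle. The obstruction to lifting this bundle together with $P$ to $\wt G$ is the difference between $t(P)$ and the image of $b$. After further shrinking it vanishes, and we obtain a topological $\wt G$-bundle $\wt P$ with $\wt P/\wt T=Y$.

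A character of $\wt T$ is a pair $(\lambda,\mu)$, where $\lambda$ is a character of $T^{sc}$ and $\mu\in\Gamma_0^\vee\subset\Gamma^\vee\otimes\Q$. Every $\lambda$ occurs. The character gives a topological line bundle $L_{\lambda,\mu}$ on $Y$, and
\begin{equation}\label{eq:c1}
c_1(L_{\lambda,\mu})=\bar\lambda+\mu(b)\in\Lambda_\Q\otimes H^*(F;\Q).
\end{equation}
Indeed, a multiple of $(\lambda,\mu)$ is a character of $T\times(\Gamma\otimes\C^\times)$, for which the formula holds by definition. Thus $\mu(b)$ plays the role of the $B$-field in the twisted Chern character of Huybrechts and Stellari \cite{HS}.

We make the following choices once and for all, independently of $P$ and $b$. Let $\{\sigma_w\}$ be a homogeneous basis of $H^*(F;\Z)$ with $\sigma_1=1$, and let $\abs{w}$ be the cohomological degree of $\sigma_w$. By Theorem \ref{thm:Hodgkin} there are elements $\kappa_w\in R(\wt T)$, with $\kappa_1=1$, whose images in $K^0(F)$ have Chern characters
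\[\sigma_w+(\textrm{terms of higher degree}).\]
These images form a basis of $K^0(F)$. Let $\theta_w$ be the image of $\kappa_w$ in the completion of the graded ring $\scP\otimes H^*(F;\Q)$ under $(\lambda,\mu)\mapsto\exp(\bar\lambda+\mu)$. Evaluation at $b$ gives $\theta_w(b)\in\Lambda_\Q\otimes H^*(F;\Q)$.

\begin{proposition}\label{pro:flagK}
The group $\scK:=\ch K^*(Y_\eta)$ is the free $\Lambda$-module with basis $\{\theta_w(b)\}$.
\end{proposition}
\begin{proof}
By the Leray--Hirsch theorem in $K$-theory, the virtual bundles defined by the $\kappa_w$ form a $K^*(\eta)$-basis of $K^*(Y_\eta)$. By \eqref{eq:c1} their Chern characters are the $\theta_w(b)$. Now apply Lemma \ref{lem:leading} (2) and Proposition \ref{pro:integral}.
\end{proof}

\section{A universal basis, the proof of Theorem \ref{thmFormula}}\label{SecBasis}
The element $\theta_w$ may have components of degree less than $\abs{w}$, which involve $\scP$. We remove them by a canonical correction, and then show that the correction is integral.

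\begin{lemma}\label{lem:unique}
Let $R$ be $\scP$ or $\Lambda_\Q$, and in the second case write $\theta_v$ for $\theta_v(b)$. For every $j$, the map
\[\bigoplus_v R^{<j-\abs{v}}\longrightarrow (R\otimes H^*(F;\Q))^{<j},\]
which takes $(q_v)$ to the part of $\sum_v q_v\theta_v$ of degree less than $j$, is bijective.
\end{lemma}
\begin{proof}
Give both sides the decreasing filtration by the degree in $R$. The map preserves it. Modulo $R^{>0}$, the element $\theta_v$ is $\sigma_v$ plus terms of higher degree. So the map on the $a$th graded pieces,
\[\bigoplus_{\abs{v}<j-a}R^a\longrightarrow R^a\otimes H^{<j-a}(F;\Q),\]
is given by a unitriangular matrix.
\end{proof}

Apply the lemma with $R=\scP$ and $j=\abs{w}$. It gives unique polynomials $q_{w,v}\in\scP^{<\abs{w}-\abs{v}}$ such that
\[s_w:=\theta_w-\sum_v q_{w,v}\theta_v\]
has filtration $\geq\abs{w}$. Let $\wt\sigma_w$ be the component of $s_w$ of degree $\abs{w}$. The case $a=0$ of the proof shows that the $q_{w,v}$ have no constant terms. Hence $\wt\sigma_w\equiv\sigma_w$ modulo $\scP^{>0}$. It follows that the $\wt\sigma_w$ form a $\scP$-basis of $\scP\otimes H^*(F;\Q)$, with $\wt\sigma_1=1$. For $g\in S$, define $\Phi_w(g)\in\scP$ and $\Phi(g)$ by
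\begin{equation}\label{eq:Phi}
1\otimes\bar g=\sum_w\Phi_w(g)\,\wt\sigma_w,\qquad \Phi(g):=\Phi_1(g).
\end{equation}
None of this depends on $P$ or $b$.

\begin{proposition}\label{pro:basis}
The classes $\wt\sigma_w(b)$ are integral and form a $\Lambda$-basis of $H^*(Y_\eta;\Z)$.
\end{proposition}
\begin{proof}
Let $\scK^{\geq j}$ be the subgroup of elements of $\scK$ of filtration $\geq j$, and put
\[C_j=\bigoplus_v\Lambda^{<j-\abs{v}}\,\theta_v(b)\subset\scK.\]
We claim that
\begin{equation}\label{eq:splitting}
\scK=C_j+\scK^{\geq j}.
\end{equation}

By Proposition \ref{pro:flagH} (1), each $\sigma_v$ lifts to an integral class on $Y_\eta$. By Lemma \ref{lem:leading} (3), this lift is the leading term of some $\xi_v\in\scK^{\geq\abs{v}}$. The restrictions $\xi_v|_F$ have leading terms $\sigma_v$, so they form a basis of $\ch K^*(F)$, and
\[\theta_v(b)|_F=\xi_v|_F+\sum_{\abs{u}>\abs{v}}n_{v,u}\,\xi_u|_F\]
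for some integers $n_{v,u}$. Replacing each $\xi_v$ by the corresponding combination, we may assume that $\xi_v\in\scK^{\geq\abs{v}}$ and $\xi_v|_F=\theta_v(b)|_F$. By Proposition \ref{pro:flagK}, this means
\[\xi_v\equiv\theta_v(b)\pmod{\Lambda^{>0}\scK}.\]
Let $\lambda\in\Lambda^a$. If $a+\abs{v}<j$, then $\lambda\theta_v(b)\in C_j$. Otherwise $\lambda\theta_v(b)$ is congruent to $\lambda\xi_v\in\scK^{\geq j}$ modulo $\Lambda^{>a}\scK$. Since $\Lambda^a=0$ for large $a$, descending induction on $a$ proves \eqref{eq:splitting}.

Now take $j=\abs{w}$, and write $\theta_w(b)=y+\xi$ with $y\in C_j$ and $\xi\in\scK^{\geq j}$. The uniqueness in Lemma \ref{lem:unique}, for $R=\Lambda_\Q$, forces $y=\sum_v q_{w,v}(b)\theta_v(b)$. Therefore $s_w(b)=\xi$ lies in $\scK^{\geq j}$. Its leading term $\wt\sigma_w(b)$ is integral by Lemma \ref{lem:leading} (3). As $\wt\sigma_w(b)$ restricts to $\sigma_w$, these classes form a basis by Proposition \ref{pro:flagH} (1).
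\end{proof}

\begin{proof}[Proof of Theorem \ref{thmFormula}]
Evaluating \eqref{eq:Phi} at $b$ gives
\[g_Y=\sum_w\Phi_w(g)(b)\,\wt\sigma_w(b).\]
The class $g_Y$ is integral. By Proposition \ref{pro:basis}, all the coefficients lie in $\Lambda$, which proves (1).

Let $\rho:H^*(Y_\eta;\Z)\to\Lambda$ take the coefficient of $\wt\sigma_1(b)=1$. It is a left inverse of the pullback from $X$, and $\rho(g_Y)=\Phi(g)(b)$. By Lemma \ref{lem:leading} (1), $\rho\otimes A$ is a left inverse of
\[H^*(\eta;A)\to H^*(Y_\eta;A).\]
The pullback of $P$ to $Y$ is induced from the $T$-torsor $P\to Y$. So the pullback of $c(P)$ is $\sum_j(g_j)_Y\otimes a_j$. Applying $\rho\otimes A$ gives (2).
\end{proof}

\begin{remark}
Take $G=PGL_2$ and $\Gamma=\Z$, so that $\scP=\Q[b]$. Let $\omega$ be the fundamental weight, $\sigma=\bar\omega$, and $\theta=\exp(\sigma+b/2)-1$. Then $\wt\sigma=\sigma+b/2$. The root $\alpha=2\omega$ satisfies $\bar\alpha=2\wt\sigma-b$ and $\bar\alpha^2=0$. Hence $\Phi(\alpha)=-b$, and $\Phi(\alpha^k)=0$ for $k\geq2$.
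\end{remark}

\section{Complex cobordism, the proof of Theorem \ref{thmMU}}\label{SecMU}
By Lemma \ref{lem:reduction} we may assume that $G$ is semisimple and simply connected. We take $\Gamma=0$, so that $\theta_w\in H^*(F;\Q)$. Let
\[\varepsilon:\Lambda_\Q\otimes H^*(F;\Q)\to\Lambda_\Q\]
be the $\Lambda_\Q$-algebra homomorphism killing $H^{>0}(F;\Q)$. Proposition \ref{pro:flagK} gives
\begin{equation}\label{eq:epsilon}
\varepsilon(\ch K^*(Y_\eta))=\Lambda.
\end{equation}
We transport this statement to $MU$ with the following result.

\begin{theorem}[Hattori, \cite{Ha}, 1966; Stong, \cite{Sto}, 1965]\label{thm:HS}
The Hurewicz homomorphism $MU_*\to K_*(MU)$ is injective with torsion-free cokernel.
\end{theorem}

Let $W$ be $X$ or $Y$, and consider the Chern--Dold character
\[\ch_{MU}:MU^*(W_\eta)\to H^*(W_\eta;\Q)\otimes MU^*.\]
As in Lemma \ref{lem:leading}, the Atiyah--Hirzebruch spectral sequence collapses and $\ch_{MU}$ is an injective ring homomorphism.

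\begin{lemma}\label{lem:MU}
\begin{enumerate}
\item We have $\ch_{MU}MU^*(\eta)=\Lambda\otimes MU^*$.
\item For every $MU$-module spectrum $E$, the map
\[MU^*(W_\eta)\otimes_{MU^*}E^*\to E^*(W_\eta)\]
is an isomorphism.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A function $u$ gives a class in $MU^1(\eta)$ with character $[u]$. The $MU^*$-algebra generated by these classes has image $\Lambda'\otimes MU^*$. Each component of $\ch_{MU}$ is given by a class in $H^{2j}(MU;MU_{2j}\otimes\Q)$, which has an integral multiple because $MU$ is of finite type. In a fixed total degree only finitely many components occur, so the denominators are bounded. The proof of Proposition \ref{pro:integral} now applies in each total degree.

(2) The graded pieces of $MU^*(W_\eta)$ for the skeletal filtration are the flat $MU^*$-modules $H^a(W_\eta;\Z)\otimes MU^*$. Hence the source has a finite filtration with graded pieces $H^a(W_\eta;\Z)\otimes E^*$. These groups also form the $E_2$ page of the spectral sequence for the target. That page is generated by products of permanent cycles, so the spectral sequence collapses. The map is therefore an isomorphism on graded pieces.
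\end{proof}

\begin{proof}[Proof of Theorem \ref{thmMU}]
Let $x\in MU^*(Y_\eta)$. As a $K$-module, $K\wedge MU$ is a wedge of suspensions of $K$. So the image of $x$ in $(K\wedge MU)^*(Y_\eta)$ is a finite sum $\sum_i\xi_i m_i$, with $\xi_i$ in the $K$-theory of $Y_\eta$ and $m_i\in K_*(MU)$. By \eqref{eq:epsilon} and the naturality of the Chern--Dold character, the element
\[(\varepsilon\otimes1)\ch_{MU}(x)\in\Lambda_\Q\otimes MU^*\]
maps into $\Lambda\otimes K_*(MU)$. By Theorem \ref{thm:HS}, the group $\Lambda\otimes(K_*(MU)/MU_*)$ is torsion-free. So this element lies in $\Lambda\otimes MU^*$.

By Lemma \ref{lem:MU} (1), $\varepsilon$ thus induces a homomorphism of $MU^*(\eta)$-algebras
\[r:MU^*(Y_\eta)\to MU^*(\eta).\]
The first cobordism Chern class of the line bundle attached to a character $\lambda$ of $T$ is killed by $r$, since its Chern--Dold character is a series in $\bar\lambda$ without constant term. By Lemma \ref{lem:MU} (2), $r\otimes E^*$ is a left inverse of $E^*(\eta)\to E^*(Y_\eta)$.

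The restriction of $c$ to $\B T$ is a power series in first Chern classes, with coefficients in $E^*$ and without constant term. These classes are nilpotent on $Y$. Hence the pullback of $c(P)$ to $Y_\eta$ is a finite sum of terms killed by $r\otimes E^*$, and $c(P)$ vanishes in $E^*(\eta)$. For the last assertion, take $E$ to be the Eilenberg--Mac Lane spectrum of $A$.
\end{proof}

\section{Groups with cyclic fundamental group}\label{SecCyclic}
Let $G$ be semisimple with $\pi$ cyclic of order $m$. We take $\Gamma=\Z$, so that $b\in\Lambda^2$, and we put $\beta=b/m\in\Lambda^2_\Q$. Choose the surjection $\Z\to\pi$ so that each representation $V$ in the definition of $d(G)$ extends to $\wt G$ with $Z=\C^\times$ acting by its standard character.

By \eqref{eq:c1}, the vector bundle associated with $\wt P$ and $V$ has Chern character $\dim V\cdot e^\beta$. Indeed, the sum of $\exp\bar\lambda$ over the weights of $V$ is $\dim V$, by Weyl group invariance. Proposition \ref{pro:integral} now gives
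\begin{equation}\label{eq:index}
d(G)\,e^\beta\in\Lambda.
\end{equation}
For $k\geq0$, define a subgroup of $\Q$ by
\[I_k=\{a\in\Q\mid a\beta^k/k!\in\Lambda\textrm{ for all }X,\ P\textrm{ and }b\}.\]
Then $I_0=\Z$, and $d(G)\in I_k$ for every $k$.

\begin{lemma}\label{lem:translate}
Let $k\geq1$ and $a\in\Q$. Suppose that for all $X$ and $P$, the class of $a\beta^k/k!$ in $\Lambda_\Q/\Lambda$ is independent of the lift $b$. Then $a\in I_{k-1}$. In particular, $I_k\subset I_{k-1}$.
\end{lemma}
\begin{proof}
Pull $P$ back to $X\times(\C^\times)^2$, with coordinates $u$ and $v$. Both $b$ and $b+m[u][v]$ lift the Tits class. Since $([u][v])^2=0$, the hypothesis says that
\[[u][v]\cdot a\beta^{k-1}/(k-1)!\]
vanishes in the Galois cohomology of $\C(X)(u,v)$ with coefficients in $\Q/\Z$. Taking residues along $v=0$ and $u=0$, we find that $a\beta^{k-1}/(k-1)!$ vanishes in $H^*(\eta;\Q/\Z)=\Lambda_\Q/\Lambda$.
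\end{proof}

\begin{proof}[Proof of Theorem \ref{thmCyclic}]
The stable cohomology vanishes in odd degrees by Theorem \ref{thmFormula}. Let $c\in H^{2k}(\B G;\Q/\Z)$ with $k\geq1$. By the same theorem there is an $a\in\Q$ such that
\begin{equation}\label{eq:monomial}
c(P)_\eta=a\beta^k/k!\pmod\Lambda
\end{equation}
for all $X$, $P$ and $b$. Lemma \ref{lem:translate} gives $a\in I_{k-1}$. The number $a$ is determined by $c$ modulo $I_k$, and $c$ is negligible exactly when $a\in I_k$. We obtain an injection
\begin{equation}\label{eq:injection}
H^{2k}_s(G;\Q/\Z)\hookrightarrow I_{k-1}/I_k.
\end{equation}
Since $\Z=I_0\supset I_1\supset\cdots\supset d(G)\Z$, both assertions follow.
\end{proof}

We turn to the half-spin group $G=HSpin_n$, where $n=4l\geq8$. Here $m=2$. A torsor $P$ gives a central simple algebra of degree $n$ over $\C(X)$ with an orthogonal involution, and $t(P)$ is its Brauer class. Conversely, an orthogonal involution comes from a half-spin torsor if its discriminant is trivial and one component of its Clifford algebra is split; see \cite{KMRT}. We need the following source of such involutions.

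\begin{proposition}[Tao, \cite{Tao}, 1995]\label{pro:Tao}
Consider a tensor product of at least three quaternion algebras with involution of the first kind. If the product involution is orthogonal, then its discriminant is trivial and one component of its Clifford algebra is split.
\end{proposition}

\begin{proposition}\label{pro:halfspin}
Let $G=HSpin_n$. If $8\mid n$, let $s$ be the $2$-adic valuation of $n$. Otherwise let $s=1$.
\begin{enumerate}
\item We have $I_k=2^{\min(k,s)}\Z$ for all $k$.
\item There is a torsor $P_0$ over an open subset of $\C^{2s}$ such that every $c\in H^{>0}(\B G;\Q/\Z)$ with $c(P_0)_\eta=0$ is negligible.
\end{enumerate}
\end{proposition}
\begin{proof}
We first show that $2^{\min(k,s)}\in I_k$. We have $2^k\in I_k$ by \eqref{eq:divided}. The vector representation and \eqref{eq:index} give $n\in I_k$. This settles the case $8\mid n$.

Suppose that $l$ is odd. The cocharacter lattice of $T$ is the union of the root lattice $D_{2l}\subset\Z^{2l}$ and its translate by $(\frac12,\dots,\frac12)$. The invariant quadratic form $Q(x)=\frac12\sum x_i^2$ is integral on $D_{2l}$ and congruent to $l/4$ modulo $\Z$ on the translate. The cocharacters of $\wt T$ are the pairs $(x,y)$, with $y\in\Gamma=\Z$, such that $y$ is even exactly when $x\in D_{2l}$. So $ly^2/4-Q(x)$ is an integer-valued quadratic form on this lattice. It is therefore an integral polynomial in the characters of $\wt T$, and defines a class in $H^4(Y_\eta;\Z)$. By \eqref{eq:c1} and $\bar Q=0$, this class is $l\beta^2$. Since $\Lambda$ is a direct summand of $H^*(Y_\eta;\Z)$, we get $l\beta^2\in\Lambda$. Together with $4\beta^2\in\Lambda$, this gives
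\begin{equation}\label{eq:square}
\beta^2\in\Lambda
\end{equation}
for every lift $b$.

The Brauer class $t(P)$ has exponent dividing $2$ and index dividing $4$. By Albert's theorem (Theorem 16.1, \cite{KMRT}) it has a lift of the form $b_0=[u_1][v_1]+[u_2][v_2]$. Put $\beta_0=b_0/2$. Then $\beta_0^3=0$, so \eqref{eq:square} gives
\[2e^{\beta_0}=2+b_0+\beta_0^2\in\Lambda.\]
For any other lift we have $\beta=\beta_0+x$ with $x\in\Lambda^2$, and $2e^\beta=2e^{\beta_0}e^x\in\Lambda$ by \eqref{eq:divided}. Hence $2\in I_k$ for all $k$.

Next we construct a torsor $P_0$ over $\C(u_1,v_1,\dots,u_s,v_s)$ whose Tits class is lifted by
\[b=\sum_{i=1}^s[u_i][v_i].\]
If $8\mid n$, Proposition \ref{pro:Tao} gives such a torsor under $HSpin_{2^s}$. Since $n/2^s$ is odd, the diagonal map $Spin_{2^s}\to Spin_n$ is an isomorphism on centers. It induces a map of half-spin groups that is an isomorphism on fundamental groups, and we extend the structure group along this map. If $l$ is odd, the action of $SL_2$ on $\C^2\otimes\C^{2l}$ preserves the product of two symplectic forms, and takes $-1$ to $-1\in SO_n$. It induces a map $PGL_2\to HSpin_n$ that is an isomorphism on fundamental groups. In this case we use the quaternion algebra $(u_1,v_1)$.

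For $k\leq s$, the class $b^k/k!$ is the $k$th elementary symmetric function of the classes $[u_i][v_i]$. Iterated residues show that it is nonzero modulo every prime. So, for $P_0$ and $k\leq s$,
\begin{equation}\label{eq:test}
a\beta^k/k!\in\Lambda\quad\textrm{only if}\quad a\in2^k\Z.
\end{equation}
This proves (1) for $k\leq s$. For $k>s$ it follows from $2^s\in I_k\subset I_s$.

Finally, (2) holds in odd degrees by Theorem \ref{thmFormula}, and in degrees $2k>2s$ by \eqref{eq:injection}. In degrees $2k\leq2s$ it follows from \eqref{eq:monomial}, \eqref{eq:test} and (1).
\end{proof}

\begin{remark}
By \eqref{eq:monomial}, a nonzero class in $H^{2k}_s(HSpin_n;\Q/\Z)$, with $k>0$, is the $k$th divided power of the Tits class modulo $2$, and $k\leq s$. Divided powers were used as invariants of algebras of exponent $2$ by Baek and Merkurjev \cite{BM}.
\end{remark}

\section{The quotient varieties $V/G$}\label{SecQuotient}
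Several varieties occur in this section, so we write $\eta_X$ for the generic point of $X$. The next lemma is standard.

\begin{lemma}\label{lem:birational}
Let $X$ and $M$ be smooth connected varieties.
\begin{enumerate}
\item The pullback $H^i(\eta_X;A)\to H^i(\eta_{X\times\C^N};A)$ is injective.
\item Let $X$ be projective, $\varphi:M\dashrightarrow X$ a rational map, and $x\in H^i(X;A)$. Then $\varphi^*x\in H^i(\eta_M;A)$ lies in the image of $H^i(M;A)$. If $M$ is rational and $i>0$, then $\varphi^*x=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
A dense open subset of $X\times\C^N$ meets some slice $X\times\{z\}$ in a dense open subset, which gives (1). For (2), choose a proper birational morphism $\nu:M'\to M$, with $M'$ smooth, such that $\psi=\varphi\nu$ is a morphism. The Gysin image $\nu_*\psi^*x$ agrees with $\varphi^*x$ on a dense open subset. If $M$ is rational, apply this with $M$ replaced by an affine space.
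\end{proof}

\begin{proof}[Proof of Theorem \ref{thmQuotient}]
Let $x\in H^i(X;A)$ with $i>0$. Following Totaro \cite{Tot}, choose a representation of $G$ and an invariant open subset $V^\circ$, whose complement has codimension greater than $i+1$, such that $V^\circ\to M=V^\circ/G$ is a torsor over a smooth variety. Then $H^i(\B G;A)\to H^i(M;A)$ is an isomorphism.

By the no-name lemma \cite{CTS}, $M$ is stably birational to $X$. After adding a trivial representation, we obtain a dominant rational map $\varphi:M\dashrightarrow X$ making $\C(M)$ purely transcendental over $\C(X)$. By Lemma \ref{lem:birational} (2) there is a class $c\in H^i(\B G;A)$ with
\begin{equation}\label{eq:stable}
c(V^\circ)_\eta=\varphi^*x.
\end{equation}
If $c$ is negligible, then $x$ has coniveau at least one by Lemma \ref{lem:birational} (1). For odd $i$, the class $c$ is negligible by Theorem \ref{thmFormula} and Lemma \ref{lem:reduction}. This proves (1). If $\pi_1(G)$ is torsion-free, it is negligible by Theorem \ref{thmMU}.

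Let $G$ be a half-spin group. Since $X$ is a finite complex, we may assume that $A$ is finitely generated, and then that it is cyclic. If $A=\Z$, then $c(P)_\eta$ vanishes rationally, as in the proof of Proposition \ref{pro:flagH}, and hence vanishes. Since $\Lambda$ is torsion-free, $H^i(\eta;\Z/N)$ injects into $H^i(\eta;\Q/\Z)$. So it remains to treat $A=\Q/\Z$.

Let $P_0$ be the torsor of Proposition \ref{pro:halfspin}, and put $M_0=(P_0\times V^\circ)/G$. This is an open subset of a vector bundle over the base of $P_0$, so it is rational. The projection $f:M_0\to M$ is surjective, and the torsors $V^\circ$ and $P_0$ have isomorphic pullbacks to $M_0$. By \eqref{eq:stable}, the pullback of $c(P_0)_\eta$ to $M_0$ is $(\varphi f)^*x$. This is zero by Lemma \ref{lem:birational} (2), so $c(P_0)_\eta=0$ by Lemma \ref{lem:birational} (1). Proposition \ref{pro:halfspin} (2) shows that $c$ is negligible.

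It remains to prove the assertion about the diagonal. Let $n=\dim X$. The cochain complex of $X$ is quasi-isomorphic to the direct sum of its shifted cohomology groups. A choice of such a quasi-isomorphism gives a decomposition
\[H^{2n}(U\times X;\Z)\cong\bigoplus_{i\geq0}H^i(U;H^{2n-i}(X;\Z)),\]
natural in the open subset $U\subset X$. The component of $[\Delta_X]-[X\times x_0]$ with $i=0$ vanishes, since this class restricts to zero on a fiber. The finitely many other components have coniveau at least one by what we have just proved. They therefore vanish together on some dense open $U$.
\end{proof}

\end{document}
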